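\documentclass[oneside,10pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\def\ga{\mathfrak{a}}
\def\gg{\mathfrak{g}}
\def\gh{\mathfrak{h}}
\def\gm{\mathfrak{m}}
\def\gq{\mathfrak{q}}
\def\gt{\mathfrak{t}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\St{{\rm St}}
\def\Ind{{\rm Ind}}
\def\Re{{\rm Re}\,}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Decay and Spherical Spectrum for Real Form Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $L^2(G/H)$ where $G$ is a real reductive group and $H$ is any
algebraic subgroup. The complexification of $G/H$ determines a Levi subgroup
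$L$, and we show that the half sum $\rho_L$ of its positive roots bounds the
matrix coefficients of every real form. When $G$ is split or complex we
determine exactly which spherical representations occur in $L^2(G/H)$. This
confirms, for the support of the spherical spectrum of those groups, the
prediction of Sakellaridis and Venkatesh, without assuming that $G/H$ is a
spherical variety. The main step is an inequality for the isotropy
representation, proved in positive characteristic by means of the Steinberg
module. As a consequence we obtain a proof of the Benoist--Kobayashi
temperedness criterion for complex groups that uses no classification, and the
optimal integrability exponents for real form families of weakly symmetric
spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Selberg \cite{Se} introduced weakly symmetric spaces as a setting for harmonic
analysis. Chen and Wolf \cite{CW} carried their classification over to
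indefinite signature by collecting the spaces $G/H$ with a common
complexification into a {\em real form family}. As they observe in \cite{WC},
the analysis is much less well understood once $H$ is noncompact. Two basic
questions are how far $L^2(G/H)$ can be from tempered, and which
representations occur in it. Here we give a bound for the first that holds for
a whole real form family and is attained in that family. We answer the second
for spherical representations when $G$ is split or complex. Neither answer
needs weak symmetry, or even homogeneity, so we work in general.

Let $G_\C$ be a connected complex reductive group with Borel subgroup $B$,
maximal torus $T\subset B$ and Weyl group $W$. Let $\gt_\R$ be the real span of
the cocharacters of $T$, and $\rho$ the half sum of the positive roots. Let
$X_\C$ be a smooth irreducible $G_\C$--variety, for example $G_\C/H_\C$. The
local structure theorem (\cite{BLV}, \cite[Theorem 4.7]{Ti}) gives a parabolic
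subgroup $P=LU\supset B$ with $T\subset L$, a quotient torus $A_X$ of $L$, and
a $P$--stable open subset
\begin{equation}\label{lst}
X^\circ=U\cdot Z\cong U\times Z,\qquad Z\cong A_X\times Y .
\end{equation}
Here $Y$ is a smooth variety, and $L$ acts on $Z$ by translations of $A_X$.

\begin{definition}\label{levi-def}
{\rm The {\bf Levi type} of $X_\C$, and of each of its real forms, is $L$.
Write $\rho=\rho_L+\rho_U$ for the contributions of the roots of $L$ and $U$,
let $\ga_X^*\subset\gt_\R^*$ be the real span of the characters of $A_X$, and
define
$$
\psi_X(\gamma)=\max_{w\in W}\,\langle w\rho_L,\gamma\rangle
\quad\text{for }\gamma\in\gt_\R .
$$}
\end{definition}

The function $\psi_X$ is even, because $-\rho_L\in W\rho_L$. If
$X_\C=G_\C/H_\C$ with $H_\C$ reductive, the roots of $L$ are the roots of the
generic stabilizer of $H_\C$ in $\gg_\C/\gh_\C$ \cite{K1}.

Suppose that $G_\C$ and $X_\C$ are defined over $\R$. Let $G$ be the group of
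real points, and let $X$ be a nonempty $G$--stable union of components of the
real points of $X_\C$. Complex groups and varieties are included by
restriction of scalars. Write $L^2(X)$ for the Hilbert space of half densities.
Let $G=K\exp(\ga)K$ be a Cartan decomposition, with $T$ chosen so that
$\ga\subset\gt_\R$, and let $\Xi$ be Harish--Chandra's spherical function.

\begin{theorem}\label{decay}
Let $f_1,f_2\in L^2(X)$, and suppose that their $K$--translates span spaces of
finite dimensions $d_1$ and $d_2$. If $g\in K\exp(\gamma)K$ with
$\gamma\in\ga$, then
$$
|\langle gf_1,f_2\rangle|\leqq (d_1d_2)^{1/2}\;\Xi(g)\,e^{\psi_X(\gamma)}\,
\|f_1\|\,\|f_2\| .
$$
When $X=G/H$, the same bound holds for $\Ind_H^G\sigma$, for every unitary
representation $\sigma$ of $H$.
\end{theorem}

The {\em spherical spectrum} of $L^2(X)$ is the set of irreducible unitary
representations that have a nonzero $K$--fixed vector and are weakly contained
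in $L^2(X)$. Let $\F$ be $\R$ or $\C$, and suppose that $G$ is split over $\F$.
A spherical representation $\pi_\Lambda$ is then determined by its
infinitesimal character $\Lambda\in\gt_\C^*/W$. When $\F=\C$ we use the
holomorphic infinitesimal character, and we take $T$, $W$ and $L$ for the
complex group $G$ itself. In both cases $\pi_\rho$ is the trivial
representation.

\begin{theorem}\label{spectrum}
If $G$ is split over $\F$ and $X$ is defined over $\F$, then the spherical
spectrum of $L^2(X)$ is exactly
$\{\pi_\Lambda\mid \Lambda\in\rho_L+i\ga_X^*\}$.
\end{theorem}

Both theorems come from an inequality for isotropy representations. If $\gamma$
acts on a vector space $E$ with real eigenvalues $a_1,\dots,a_n$, we follow
\cite{BK1} and write $\rho_E(\gamma)=\frac12\sum|a_i|$.

\begin{theorem}\label{weights}
Let $\gamma\in\gt_\R$, and let $x\in X_\C$ be fixed by $\exp(\R\gamma)$. Then
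$$
\rho_{T_xX_\C}(\gamma)\geqq \tfrac12\rho_{\gg_\C}(\gamma)-\psi_X(\gamma).
$$
\end{theorem}

The right hand side is the least value of $\rho_{T_y(G_\C/P)}(\gamma)$ over the
fixed points $y$ in $G_\C/P$. Thus the flag manifold is the extreme case among
all varieties of a given Levi type.

In Section \ref{sec2} we prove Theorem \ref{weights}. After reduction modulo
$p$, the Steinberg module appears in a twist of the Frobenius neighborhood of a
generic point. Since it is projective it must appear at every point, and that
forces the isotropy weights to be large.

In Section \ref{sec3} we turn the inequality into a volume estimate and prove
Theorem \ref{decay}. In Section \ref{sec4} we combine that estimate with a
theorem of Knop on infinitesimal characters, and with a limit along the torus
$A_X$, to prove Theorem \ref{spectrum}.

Finally, in Section \ref{sec5} we read off the consequences for temperedness,
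for integrability and for a conjecture of Clozel. We tabulate the exponents for
the twelve nonsymmetric real form families of \cite{CW} that come from simple
groups.

The closest earlier work is that of Benoist and Kobayashi. They showed that
temperedness of $L^2(G/H)$ is equivalent to $\rho_\gh\leqq\rho_{\gg/\gh}$
(\cite{BK1}, \cite{BK2}). For complex groups they showed that it is also
equivalent to the existence of regular elements in $\gh^\perp$, in other words
to $L=T$ (\cite{BK3}, \cite{BK4}). That is the case $\psi_X=0$ of our results
for homogeneous spaces. Their proof passes through a classification. The
strategy of our Section \ref{sec3} is theirs, combined with arguments of Herz
and of Cowling, Haagerup and Howe \cite{CHH}. The use of the Steinberg module
in Section \ref{sec2} is related to its use in Frobenius splitting \cite{BrK}.

For spherical varieties, Sakellaridis and Venkatesh \cite{SV} conjecture that
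$L^2(X)$ is described by Arthur parameters whose $SL(2)$ is principal in the
dual of $L$. Theorem \ref{spectrum} is what this predicts for the support of
the spherical spectrum. Over $p$--adic fields that spectrum was computed for a
class of spherical varieties in \cite{Sa}. Over $\R$, Harris and Oshima
\cite{HO} describe the asymptotic cone of the Plancherel support, and
\cite{DKKS} and \cite{KS} develop the Plancherel theory of real spherical
spaces. We do not obtain a full Plancherel formula: multiplicities, Plancherel
densities and the nonspherical discrete series are not determined here.

\section{The Steinberg Module and Isotropy Representations}\label{sec2}

In this section we prove Theorem \ref{weights}, writing $G$ and $X$ for $G_\C$
and $X_\C$.

The Zariski closure of $\exp(\R\gamma)$ is a torus that fixes $x$. Both sides
of the inequality are continuous and positively homogeneous on the real span of
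its cocharacters, so we may take $\gamma$ to be a cocharacter. After passing to
a finite cover and replacing $\gamma$ by a multiple, we may assume that $G$ is
the product of a torus and a simply connected group. Moving $x$ and $\gamma$ by
the normalizer of $T$, we may assume that $\gamma$ is dominant. If
$a_1,\dots,a_n$ are the weights of $\gamma$ on $T_xX$, we then have to prove
\begin{equation}\label{goal}
2\langle\rho,\gamma\rangle\leqq \sum_i|a_i|+2\psi_X(\gamma).
\end{equation}

Shrink $Y$ so that it has a nowhere vanishing form $dy$ of top degree. With the
invariant forms $du$ on $U$ and $da$ on $A_X$, we obtain a generator
$\omega=du\wedge da\wedge dy$ of the canonical bundle $\omega_X$ over
$X^\circ$. It is a $P$--eigenvector of weight $-2\rho_U$.

The action of $G$ on $X$, the point $x$, the decomposition (\ref{lst}) and the
form $\omega$ are all defined over a finitely generated subring of $\C$. Invert
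finitely many elements of that ring, and reduce modulo a maximal ideal. We
obtain the same data over an algebraically closed field $k$ of odd
characteristic $p$, with $X$ still smooth and irreducible, and with the same
weights $a_i$. For the rest of the section we work over $k$.

Let $u(\gg)$ be the restricted enveloping algebra, and let $e_\alpha$ be root
vectors. The Steinberg module $\St$ is the simple $u(\gg)$--module of highest
weight $(p-1)\rho$. We use three of its properties; see
\cite[II.3.18 and II.10.2]{J}.
\begin{itemize}
\item[(S1)] In any $u(\gg)$--module, a nonzero vector of weight $(p-1)\rho$
that is killed by all $e_\alpha$, $\alpha>0$, generates a copy of $\St$.
\item[(S2)] $\St$ is projective and injective. So there is a central idempotent
$\varepsilon\in u(\gg)$ such that $\varepsilon M$ is the sum of all the copies
of $\St$ in $M$, for every module $M$.
\item[(S3)] The element $E=\prod_{\alpha>0}e_\alpha^{\,p-1}$ acts on $\St$ by a
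nonzero operator.
\end{itemize}

As $p$ is odd, $(p-1)\rho_L$ is a weight. Let $V$ be the Weyl module of $G$
that has it as an extremal weight, and let $v\ne0$ be a vector of that weight.
The weights of $V$ lie in the convex hull of $(p-1)W\rho_L$. For a positive
root $\alpha$ of $L$ and $j>0$, the weight $(p-1)\rho_L+j\alpha$ is longer than
$(p-1)\rho_L$, so it is not a weight of $V$. Thus $v$ is an eigenvector of
$B\cap L$. Consider the $G$--equivariant vector bundle
$$
\cF=\omega_X^{(1-p)/2}\otimes V .
$$
The first factor is the analog modulo $p$ of the bundle of half densities.

The algebra $u(\gg)$ acts on $\cF$ by differential operators that commute with
multiplication by $p^{th}$ powers of functions. As $X$ is smooth, $\cF$ is
locally free of finite rank over the sheaf $\cO_X^p$ of $p^{th}$ powers. Its
fiber as an $\cO_X^p$--module at a point $z$ is the finite dimensional
$u(\gg)$--module
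$$
M_z=\cF_z/(t_1^p,\dots,t_n^p)\cF_z\,,
$$
where $t_1,\dots,t_n$ are local parameters at $z$.

\begin{lemma}\label{everywhere}
For every $z\in X$ the module $M_z$ contains $\St$.
\end{lemma}

\begin{proof}
Define a section $s$ of $\cF$ over $X^\circ$ by
$$
s(u\cdot z')=\omega^{(1-p)/2}\otimes uv\quad\text{for }u\in U,\ z'\in Z .
$$
It vanishes nowhere and is $U$--invariant. The group $B\cap L$ normalizes $U$
and preserves $Z$. It acts on $\omega^{(1-p)/2}$ with weight $(p-1)\rho_U$ and
on $v$ with weight $(p-1)\rho_L$. So $s$ is a $B$--eigenvector of weight
$(p-1)\rho$. By (S1), $\varepsilon M_z\ne0$ for $z\in X^\circ$.

Now $\varepsilon$ is an idempotent endomorphism of the locally free
$\cO_X^p$--module $\cF$. Its image is a direct summand, so it has constant rank
on the connected variety $X$. Hence $\varepsilon M_z\ne0$ for all $z$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{weights}}]
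Since $\gamma$ fixes $x$, it defines a grading of $M_x$ that is compatible with
its grading of $u(\gg)$. Call the difference between the largest and smallest
degrees in a graded space its {\em width}. The element $E$ is homogeneous of
degree $2(p-1)\langle\rho,\gamma\rangle$. It acts nontrivially on $M_x$ by
Lemma \ref{everywhere} and (S3). So the width of $M_x$ is at least
$2(p-1)\langle\rho,\gamma\rangle$.

On the other hand, $M_x$ has a $\gamma$--stable filtration whose associated
graded space is
$$
k[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p)\;\otimes\;(\text{a line})\;\otimes\;V,
$$
where $t_i$ has degree $-a_i$. The first factor has width $(p-1)\sum|a_i|$, and
$V$ has width $2(p-1)\psi_X(\gamma)$. Dividing by $p-1$ gives (\ref{goal}).
\end{proof}

\section{Decay of Matrix Coefficients for All Real Forms}\label{sec3}

We return to the real group $G$ and write $\psi$ for $\psi_X$. Extend it to $G$
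by $\psi(k\exp(\gamma)k')=\psi(\gamma)$. Let $\tau$ be the irreducible
representation of $G_\C$ with extremal weight $2\rho_L$. Give it an inner
product for which $K$ is unitary and $\ga$ is hermitian. Then
$e^{2\psi(g)}=\|\tau(g)\|$. It follows that
\begin{equation}\label{norm}
\psi(gg')\leqq\psi(g)+\psi(g'),\qquad \psi(g^{-1})=\psi(g),\qquad
\psi(m)\leqq\psi(mn).
\end{equation}
In the last inequality $Q=MN$ is a standard parabolic subgroup of $G$, with
$m\in M$ and $n\in N$. It holds because $\tau(mn)$ is block triangular with
block diagonal part $\tau(m)$.

Let a group act on a manifold, and let $C$ be a compact subset. Choose a smooth
positive density, let $1_C$ be the resulting half density supported on $C$, and
define
$$
c_C(g)=\langle g1_C,1_C\rangle .
$$
A different density changes $c_C$ by a factor that is bounded above and below.
We write $\lesssim$ for an inequality up to a constant independent of the group
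element.

\begin{lemma}\label{torus}
Let $S$ be a union of components of the real points of a smooth affine variety
on which a split torus with Lie algebra $\ga$ acts. Let $\eta:\ga\to\R$ be
Lipschitz. Suppose that $\rho_{T_zS}(\gamma)\geqq\eta(\gamma)$ whenever
$\exp(\R\gamma)$ fixes $z\in S$. Then
$c_C(\exp\gamma)\lesssim e^{-\eta(\gamma)}$ for every compact $C\subset S$.
\end{lemma}

\begin{proof}
Let $z\in S$ be a point whose orbit under the complex torus is closed. The real
regular functions are spanned by weight vectors. So there is an equivariant
regular map $\Phi=(x_1,\dots,x_n):S\to\R^n$, \'etale at $z$, where the torus
acts diagonally on $\R^n$ with some weights $w_i$. Let
$I=\{i\mid x_i(z)\ne0\}$. The set where $\Phi$ is not \'etale, or where some
$x_i$ with $i\in I$ vanishes, is Zariski closed, invariant, and disjoint from
the orbit of $z$. Hence there is a real invariant regular function $h_z$ that
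vanishes on that set and has $h_z(z)=1$.

Every point of $S$ has such a point $z$ as its limit under a one parameter
subgroup of $\exp\ga$. So the invariant open sets $\{|h_z|>\frac12\}$ cover
$S$, and finitely many of them cover $C$. Thus $c_C\leqq\sum c_{C_z}$, a finite
sum, where $C_z=C\cap\{|h_z|\geqq\frac12\}$. It suffices to treat one $C_z$.

Use the density $\Phi^*|dx|$ near $C_z$. The map $\Phi$ is boundedly finite to
one on $C_z$, and $\Phi(C_z)$ lies in a box. Comparing with the box,
$$
c_{C_z}(\exp\gamma)\lesssim\prod_ie^{-|w_i(\gamma)|/2}.
$$
For $i\in I$, $|x_i|$ is bounded above and below on $C_z$. So the left side is
zero unless $\gamma$ is within a bounded distance of some $\gamma'$ with
$w_i(\gamma')=0$ for all $i\in I$. Such a $\gamma'$ fixes $\Phi(z)$, hence
fixes $z$, and
$\frac12\sum|w_i(\gamma')|=\rho_{T_zS}(\gamma')\geqq\eta(\gamma')$. The lemma
follows because $\eta$ and the $|w_i|$ are Lipschitz.
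\end{proof}

Now let $H$ be the group of real points of an algebraic subgroup. By the
theorem of Borel and Tits \cite{BT}, we may conjugate $H$ into a standard
parabolic subgroup $Q=MN$ in such a way that $H=H_M\ltimes H_N$, with
$H_M=H\cap M$ reductive and $H_N=H\cap N$. If $H$ is reductive we take $Q=G$.
Let $N=N_0\supset N_1\supset\dots\supset N_r=\{1\}$ be the descending central
series, and define
$$
V_j=N_j/\bigl(N_{j+1}(H\cap N_j)\bigr),\qquad
S=M\times_{H_M}(V_0\oplus\dots\oplus V_{r-1}).
$$
Each $V_j$ is a real representation space of $H_M$. So $S$ is a union of
components of the real points of a smooth affine $M$--variety. The next lemma
follows \cite{BK2}.

\begin{lemma}\label{dominate}
For every compact $C\subset Q/H$ there is a compact $C'\subset S$ such that
$c_C(mn)\lesssim c_{C'}(m)$ for $m\in M$ and $n\in N$.
\end{lemma}

\begin{proof}
Consider the tower
$$
Q/H=Q/HN_r\to\dots\to Q/HN_1\to Q/HN_0=M/H_M .
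$$
Since $N$ acts trivially on $N_j/N_{j+1}$, the map $Q/HN_{j+1}\to Q/HN_j$ is a
bundle of affine spaces modeled on the pullback of
$\mathcal{V}_j=M\times_{H_M}V_j$. The element $mn$ acts on its fibers by affine
maps, whose linear part is the action of $m$ on $\mathcal{V}_j$. Choose a
density on $M/H_M$ and Lebesgue measures on the fibers of the $\mathcal{V}_j$.
These give densities on both $Q/H$ and $S$. The Jacobian of $mn$ on $Q/H$ and
the Jacobian of $m$ on $S$ are then the same function of the base point in
$M/H_M$.

Choose a compact set $C_j\subset\mathcal{V}_j$ that contains the difference of
any two points, lying in a common fiber, of the image of $C$ in $Q/HN_{j+1}$.
Let $C'$ be the fiber product of the $C_j$ over the image of $C$ in $M/H_M$.
The image of $C\cap mnC$ in $Q/HN_{j+1}$ meets each fiber in a set whose
differences lie in $C_j\cap mC_j$. That set is therefore contained in a
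translate of the corresponding fiber of $C_j\cap mC_j$. Now integrate
successively over the fibers of the tower.
\end{proof}

\begin{proposition}\label{homog}
Suppose that
$\rho_{T_x(G/H)}(\gamma)\geqq\frac12\rho_\gg(\gamma)-\psi(\gamma)$ whenever
$\gamma\in\ga$ and $\exp(\R\gamma)$ fixes $x\in G/H$. Then
$$
|\langle gf_1,f_2\rangle|\leqq\Xi(g)\,e^{\psi(g)}\,\|f_1\|\,\|f_2\|
$$
for all $K$--fixed $f_1,f_2\in L^2(G/H)$.
\end{proposition}

\begin{proof}
Let $\gamma$ fix $z\in S$. Then it fixes the base point
$x\in M/H_M\subset G/H$ of $z$. Its weights on $T_zS$ are its weights on
$T_x(Q/H)$, and $T_x(G/H)$ has in addition the weights of $\gg/\gq$. Since
$\rho_\gg=\rho_\gm+2\rho_{\gg/\gq}$,
$$
\rho_{T_zS}(\gamma)\geqq\tfrac12\rho_\gm(\gamma)-\psi(\gamma).
$$
Let $\Xi_M$ be the Harish--Chandra function of $M$. It satisfies
$e^{-\rho_\gm(\gamma)/2}\leqq\Xi_M(\exp\gamma)$. So Lemmas \ref{torus} and
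\ref{dominate}, with the Cartan decomposition of $M$, give
$$
c_C(mn)\lesssim\Xi_M(m)\,e^{\psi(m)}
$$
for every compact $C\subset Q/H$.

Now use $L^2(G/H)=\Ind_Q^GL^2(Q/H)$. Take $C$ to be stable under $K\cap M$. For
$k\in K$ write $gk=k'mn$ with $k'\in K$, and let $\delta_Q$ be the modular
function of $Q$. Then $\psi(m)\leqq\psi(g)$ by (\ref{norm}), so
$$
c_{KC}(g)\lesssim\int_K\delta_Q(m)^{-1/2}\,c_C(mn)\,dk
\lesssim e^{\psi(g)}\int_K\delta_Q(m)^{-1/2}\,\Xi_M(m)\,dk
=e^{\psi(g)}\,\Xi(g).
$$
The last equality is induction in stages. Every compact subset of $G/H$ lies in
some $KC$. Hence $|\langle gf,f\rangle|\leqq c_f\,\Xi(g)e^{\psi(g)}$ for every
continuous compactly supported $f$, with a constant $c_f$.

We remove the constant as in \cite{CHH}. Let $\mu_g$ be the $K$--biinvariant
probability measure on $KgK$, and let $R$ be the operator by which it acts. The
positive operator $(R^*R)^j$ is the action of the probability measure
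$(\mu_{g^{-1}}*\mu_g)^{*j}$. By (\ref{norm}), $\psi\leqq2j\psi(g)$ on the
support of that measure. Since $\Xi$ is a spherical function, its integral
against that measure is $\Xi(g)^{2j}$. Thus
$$
\langle(R^*R)^jf,f\rangle\leqq c_f\bigl(\Xi(g)e^{\psi(g)}\bigr)^{2j}
\quad\text{for all }j .
$$
Such $f$ are dense, so the spectral theorem gives
$\|R\|\leqq\Xi(g)e^{\psi(g)}$. Finally
$\langle gf_1,f_2\rangle=\langle Rf_1,f_2\rangle$ when $f_1$ and $f_2$ are
$K$--fixed.
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{decay}}]
By Rosenlicht's theorem, $X_\C$ has a dense invariant open subset, defined over
$\R$, with a smooth morphism whose fibers are the $G_\C$--orbits. So $L^2(X)$
is a direct integral of representations $L^2(G/H)$, where $G/H$ runs over the
real orbits in that subset. At a point $x$ of such an orbit, the stabilizer
acts trivially on the normal space. So $\rho_{T_x(G/H)}=\rho_{T_xX}$, and
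Theorem \ref{weights} supplies the hypothesis of Proposition \ref{homog}. That
proves the bound for $K$--fixed vectors.

Let $f$ be a $K$--finite vector in $L^2(X)$, or in $\Ind_H^G\sigma$ when
$X=G/H$. Let $e_1,\dots,e_d$ be an orthonormal basis of the span of $Kf$, and
define $\widetilde f=(\sum|e_i|^2)^{1/2}$ pointwise. Then $\widetilde f$ is a
$K$--fixed vector in $L^2(X)$ of norm $d^{1/2}$, and
$|f|\leqq\|f\|\widetilde f$ pointwise. The general bound follows.
\end{proof}

Since the bound is uniform on each finite sum of $K$--isotypic subspaces, it
passes to limits of matrix coefficients:

\begin{corollary}\label{weak}
The $K$--finite matrix coefficients of any unitary representation weakly
contained in $L^2(X)$ are $\lesssim\Xi(g)e^{\psi_X(g)}$.
\end{corollary}

\section{The Spherical Spectrum for $G$ Split or Complex}\label{sec4}

Now $G$ is split over $\F$, so $\ga=\gt_\R$. In (\ref{lst}) everything can be
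taken over $\F$; see \cite{KK} for $\F=\R$. We write $P$, $L$, $U$ and $A_X$
for the groups of $\F$--points, and $Z$ for the part of the slice that lies in
$X$. Then $U\times Z$ is open in $X$, and its complement has measure zero. We
fix a $W$--invariant inner product on $\gt_\R^*$. The roots of $L$ are
orthogonal to $\ga_X^*$, so
\begin{equation}\label{orth}
\rho_L\perp\ga_X^* .
\end{equation}

The first lemma comes from the following theorem of Knop \cite{K2}. An element
of the center $Z(\gg_\C)$ of the enveloping algebra acts as zero on the
functions on $X_\C$ if its Harish--Chandra polynomial vanishes on $\rho$ plus
the complex span of the weights of the rational $B$--eigenfunctions.

\begin{lemma}\label{sheet}
If $\pi_\Lambda$ is weakly contained in $L^2(X)$, then
$\Lambda\in W(\rho_L+\ga_X^*\otimes\C)$.
\end{lemma}

\begin{proof}
Apply Knop's theorem to the canonical bundle of $X_\C$ with its zero section
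removed, under the group $G_\C\times\C^*$. Homogeneous functions on that
variety are local sections of the powers $\omega_X^t$. By (\ref{lst}), the
weights of the rational $B$--eigenvectors in $\omega_X^t$ lie in
$\ga_X^*-2t\rho_U$. So an element of $Z(\gg_\C)[t]$ acts as zero on every
$\omega_X^t$ if it vanishes on the closed subvariety
$$
\{(\rho-2t\rho_U+\lambda,\;t)\mid t\in\C,\ \lambda\in\ga_X^*\otimes\C\}
\subset(\gt_\C^*/W)\times\C .
$$
Now set $t=\frac12$. We obtain elements of $Z(\gg_\C)$ that act as zero on half
densities, and whose common zero set is $W(\rho_L+\ga_X^*\otimes\C)$. They
annihilate the smooth vectors of every representation weakly contained in
$L^2(X)$.
\end{proof}

\begin{proposition}\label{upper}
If $\pi_\Lambda$ is weakly contained in $L^2(X)$, then
$\Lambda\in W(\rho_L+i\ga_X^*)$.
\end{proposition}

\begin{proof}
Choose $\Lambda$ with $\Re\Lambda$ dominant, and let $d=\dim_\R\F$. Then
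$\pi_\Lambda$ is the spherical Langlands quotient with parameter $\Lambda$, so
$d(\Lambda-\rho)$ is a leading exponent of its matrix coefficients
\cite[Chapter VIII]{Kn}. By Corollary \ref{weak}, those coefficients are
bounded at $\exp\gamma$, $\gamma$ dominant, by a polynomial times
$e^{d(\psi_X(\gamma)-\langle\rho,\gamma\rangle)}$. The factor $d$ comes from
restriction of scalars. Hence
$\langle\Re\Lambda,\gamma\rangle\leqq\psi_X(\gamma)$ for all dominant $\gamma$.
Taking $\gamma$ dual to $\Re\Lambda$ gives $|\Re\Lambda|\leqq|\rho_L|$.

By Lemma \ref{sheet}, $\Lambda=w(\rho_L+\lambda)$ with
$\lambda\in\ga_X^*\otimes\C$. By (\ref{orth}),
$|\Re\Lambda|^2=|\rho_L|^2+|\Re\lambda|^2$. So $\Re\lambda=0$.
\end{proof}

For the converse, let $P^-=LU^-$ be the opposite parabolic subgroup. Let $U^-$
act trivially on $Z$, and put $X_0=G\times_{P^-}Z$. This is the horospherical
degeneration of $X$, as in \cite{K1} and \cite{SV}. It also contains
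$U\times Z$ as an open set of full measure. So we have two representations of
$G$ on the Hilbert space $L^2(U\times Z)$, one from $X$ and one from $X_0$.

\begin{proposition}\label{limit}
$L^2(X_0)$ is weakly contained in $L^2(X)$.
\end{proposition}

\begin{proof}
Choose $\gamma\in\ga$, central in the Lie algebra of $L$, on which all roots of
$U$ are negative. Let $a_t=\exp(t\gamma)$, and define a diffeomorphism $r_t$ of
$U\times Z$ by $r_t(u,z)=(u,a_tz)$.

Fix $g\in G$. For $u$ in an open set of full measure we can write
$gu=u'\ell\,\overline u$, with $u'\in U$, $\ell\in L$ and $\overline u\in U^-$
depending smoothly on $u$. In $X_0$ we have $g(u,z)=(u',\ell z)$. In $X$ we have
$$
g\,r_t(u,z)=u'\ell\,a_t\,(a_t^{-1}\overline u\,a_t)z .
$$
As $t\to+\infty$, $a_t^{-1}\overline u\,a_t\to1$. So for large $t$ we can write
$(a_t^{-1}\overline u\,a_t)z=u_tz_t$ with $u_t\in U$ and $z_t\in Z$, and
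$(u_t,z_t)\to(1,z)$. Since $a_t$ commutes with $\ell$,
$$
r_t^{-1}g\,r_t(u,z)=\bigl(u'\,\ell(a_tu_ta_t^{-1})\ell^{-1},\ \ell z_t\bigr).
$$
Conjugation by $a_t$ contracts $U$. So the right side converges to
$(u',\ell z)$, together with its derivatives, locally uniformly in $(u,z)$.

It follows that the unitary operators $r_t^{-1}g\,r_t$ converge strongly to the
action of $g$ on $L^2(X_0)$. Thus every diagonal matrix coefficient of
$L^2(X_0)$ is a bounded pointwise limit of diagonal matrix coefficients of
$L^2(X)$, and that implies weak containment.
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{spectrum}}]
One inclusion is Proposition \ref{upper}. For the other, note that
$L^2(X_0)=\Ind_{P^-}^GL^2(Z)$. The group $L$ acts on $Z$ through an open
subgroup of finite index in $A_X$, by translations. So $L^2(Z)$ weakly contains
the character $\chi_\lambda(\ell)=|\ell^\lambda|^{\,id}$ for every
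$\lambda\in\ga_X^*$. By Proposition \ref{limit} and continuity of induction,
$L^2(X)$ weakly contains $\Ind_{P^-}^G\chi_\lambda$. The $K$--fixed vector of
that representation generates $\pi_{\rho_L+i\lambda}$.
\end{proof}

\section{Special Cases: Tempered Spaces and Weakly Symmetric Families}
\label{sec5}

Let $G$ be semisimple, and let $\varpi_j$ be the fundamental coweights of
$G_\C$. Define
\begin{equation}\label{exponent}
p_X=\max_j\;\frac{2\langle\rho,\varpi_j\rangle}
{\langle\rho,\varpi_j\rangle-\psi_X(\varpi_j)}\;\in[2,\infty].
\end{equation}
This number depends only on the Levi type. It is unchanged by restriction of
scalars, so it is an invariant of the real form family.

\begin{corollary}\label{lp}
For every real form $X$, the $K$--finite matrix coefficients of $L^2(X)$ lie in
$L^p(G)$ for all $p>p_X$. If $L$ is a torus then $L^2(X)$ is tempered. If $G$
is split or complex, then $p_X$ cannot be replaced by a smaller number, and
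$L^2(X)$ is tempered only if $L$ is a torus.
\end{corollary}

\begin{proof}
The function $\psi_X$ is linear on the dominant chamber, so
$\rho-\psi_X\geqq(2/p_X)\rho$ there. On the positive chamber of $\ga$, $\Xi$ is
bounded by a polynomial times $e^{-\rho}$, and the density of Haar measure is
bounded by $e^{2\rho}$. So the first statement follows from Theorem
\ref{decay}. If $L$ is a torus then $p_X=2$, and $L^2(X)$ is tempered by
\cite{CHH}.

Let $G$ be split or complex, and suppose that all coefficients of $K$--fixed
vectors lie in $L^p(G)$. By the closed graph theorem their $L^p$ norms are
bounded on unit vectors. By Theorem \ref{spectrum} and Fatou's lemma, the
spherical function of $\pi_{\rho_L}$ then lies in $L^p(G)$. Its leading
exponent shows that $p\geqq p_X$ \cite[Chapter VIII]{Kn}. Finally,
$\pi_{\rho_L}$ is tempered only when $\rho_L=0$.
\end{proof}

For complex $G$ and homogeneous $X$, the statement about temperedness is the
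theorem of \cite{BK4}.

Clozel \cite{Cl} deduced from Arthur's conjectures that restriction, tensor
product and induction should each carry unramified representations of a given
$SL(2)$--type to representations of a single $SL(2)$--type. Venkatesh \cite{V}
proved this for $p$--adic general linear groups. For a spherical representation
the type is recorded by $\Re\Lambda$. Here is the archimedean statement for the
quasiregular representations on flag manifolds.

\begin{corollary}\label{clozel}
Let $G'\subset G$ be split reductive groups over $\F$. Let $P_1,P_2\subset G$
and $P'\subset G'$ be parabolic subgroups. For each of the representations
$$
L^2(G/P_1)|_{G'}\,,\qquad L^2(G/P_1)\otimes L^2(G/P_2),\qquad
\Ind_{G'}^GL^2(G'/P'),
$$
all members of the spherical spectrum have the same real part, up to the Weyl
group. That real part is $\rho_L$ for a Levi subgroup $L$.
\end{corollary}

\begin{proof}
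Apply Theorem \ref{spectrum} to the $G'$--variety $G/P_1$, and to the
$G$--varieties $G/P_1\times G/P_2$ and $G/P'$.
\end{proof}

We close with the families that come from Kr\"amer's list of nonsymmetric
weakly symmetric spaces of simple groups, numbered as in
\cite[Section 2]{CW}. The roots of $L$ are read from the generic stabilizer in
$\gg_\C/\gh_\C$, and $p_X$ is computed from (\ref{exponent}).

For example, in case (9) the group $Spin(7)$ acts on $\C^7\oplus\C^8$ with
generic stabilizer $SL(3)$. In the usual coordinates for $B_4$, the dominant
conjugate of $\rho_L$ is $(1,1,0,0)$, and
$\rho=(\frac72,\frac52,\frac32,\frac12)$. The maximum in (\ref{exponent}) is
attained at $\varpi_2=(1,1,0,0)$, where it equals $12/(6-2)=3$.

\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|r|l|l|l|}\hline
\multicolumn{4}{|c|}{Levi Types and Exponents for Weakly Symmetric Real Form
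Families}\\ \hline\hline
 & $G_\C/H_\C$ & roots of $L$ & $p_X$\\ \hline
(1) & $SL(m+n)/[SL(m)\times SL(n)]$, $m>n$ & $A_{m-n-1}$ & $(m+n-1)/n$\\
(2) & $SO(2n)/SL(n)$, $n$ odd & $\frac{n-1}{2}A_1$ & $2n/(n-1)$\\
(3) & $E_6/Spin(10)$ & $A_3$ & $11/4$\\
(4) & $SL(2n+1)/Sp(n)$ & none & $2$\\
(5) & $SL(2n+1)/[Sp(n)\times GL(1)]$ & none & $2$\\
(6) & $Spin(7)/G_2$ & $A_2$ & $4$\\
(7) & $G_2/SL(3)$ & $A_1$ (long) & $3$\\
(8) & $SO(10)/[Spin(7)\times SO(2)]$ & $A_1$ & $7/3$\\
(9) & $SO(9)/Spin(7)$ & $A_2$ & $3$\\
(10) & $Spin(8)/G_2$ & $A_1$ & $5/2$\\
(11) & $SO(2n+1)/GL(n)$ & none & $2$\\
(12) & $Sp(n)/[Sp(n-1)\times GL(1)]$ & $C_{n-2}$ & $n$\\ \hline
\end{tabular}
\end{equation}

In each line, the exponent is valid for every algebraic member of the family,
whatever its signature. It is optimal for the complex member and for the
members with $G$ split. For those members Theorem \ref{spectrum} gives the
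whole spherical spectrum.

\end{document}
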